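\documentclass[a4paper]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fX}{\mathfrak{X}}
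\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\bs}{\bar\sigma}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\Tay}{\operatorname{Tay}}

\title{$P$-adic $L$-functions for GL$_2$ beyond the balanced region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Barrera Salazar and Williams attached a $p$-adic $L$-function to every small slope cuspidal eigenform for $\GL_2$ over a number field $F$. It interpolates the twists in one critical region, the balanced one. If the maximal CM subfield of $F$ has degree $2e$, there are $3^e$ critical regions, and all but three of them are mixed: balanced at some infinite places and unbalanced at others. We construct a $p$-adic $L$-function for every region that is compatible with the primes above $p$. At the unbalanced primes there is no hypothesis on the form, and at the balanced primes any finite slope is allowed. In particular, we obtain a unique bounded measure whenever the automorphic form of Panchishkin's condition holds. The form need not be a base change or conjugate self-dual, and $F$ need not have a $p$-ordinary CM type.
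\end{abstract}

\section*{Introduction}

A $p$-adic $L$-function records congruences between the critical values of twists of a complex $L$-function. One complex $L$-function usually has several $p$-adic counterparts. Its critical twists fall into \emph{regions}, the Gamma factors and periods change from one region to the next, and the conjectures of Coates--Perrin-Riou and Panchishkin \cite{CPR,Pan} apply to each region separately. The best known example is a classical modular form over an imaginary quadratic field, where the $p$-adic $L$-functions of the different regions \cite{Hid88,BDP} play quite different roles in Iwasawa theory.

For $\GL_2$ over a general number field $F$, Barrera Salazar and Williams \cite{BW} used overconvergent modular symbols to construct the $p$-adic $L$-function of a small slope eigenform. Their main theorem covers the twists with $0\le \mathbf j\le\mathbf k$, which make up the \emph{balanced} region. If $F$ has no CM subfield, there is no other region. Otherwise the balanced region contains only finitely many of the infinitely many critical infinity types. Williams \cite[\S1.1]{Wil} raises the problem of interpolating the rest. Constructions through Shimura varieties, such as \cite{Hid88,BDP,EHLS}, require the form to be a base change or conjugate self-dual up to twist.

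The closest earlier work without such a requirement is that of D.~Liu \cite{Liu} on $\GL_n\times\GL_n$. For $n=2$, with one factor Eisenstein, it interpolates products $L(\frac12,\pi\otimes\chi\rho)L(\frac12,\pi\otimes\xi\rho)$ in which both factors are twisted by the same character $\rho$. It assumes that $\pi$ is ordinary at every prime above $p$, it involves finitely many infinity types, and it gives a bounded measure when a CM type is $p$-ordinary. Here we interpolate a single $L$-value over a whole region, without these hypotheses.

\subsection*{Summary of the results}

Let $F$ contain a CM field, let $\Sigma$ be its set of embeddings, and let $\pi$ be a cohomological cuspidal representation of $\GL_2(\A_F)$ of weight $(k_\sigma)$. An algebraic Hecke character $\chi$ has an index $\mathbf j=(j_\sigma)\in\Z^\Sigma$, which is a shift of its infinity type. If $L(\frac12,\pi\otimes\chi)$ is critical, the \emph{region} of $\chi$ is the partition $\cR=(\Sigma^-,\Sigma^0,\Sigma^+)$ of $\Sigma$ according to whether
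\[
j_\sigma<0,\qquad 0\le j_\sigma\le k_\sigma,\qquad\text{or}\qquad j_\sigma>k_\sigma .
\]
We call $\cR$ \emph{$p$-compatible} if embeddings that induce the same prime above $p$ lie in the same part. The primes above $p$ then fall into three sets $B^-,B^0,B^+$. The balanced region is always $p$-compatible. Every region is $p$-compatible if $p$ splits completely in the maximal CM subfield of $F$.

\begin{thmA}
Let $\cR$ be any $p$-compatible region. Choose a finite slope refinement of $\pi$ at each prime in $B^0$, and let $h$ be the sum of the slopes. Then there is an $h$-admissible distribution $\mu_{\pi,\cR}$ on the ray class group $\mathrm{Cl}_F(p^\infty)$ such that, for every $\chi$ in $\cR$ of conductor dividing $p^\infty$,
\[
\frac{\mu_{\pi,\cR}(\hat\chi)}{\Omega_p^{\mathbf j}}
=E_\infty(\chi)\prod_{\fp\mid p}E_\fp(\chi)\cdot
\frac{L(\frac12,\pi\otimes\chi)}{\Omega_{\pi,\cR}\,\Omega_\infty^{\mathbf j}}\ \in\ \Qb .
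\]
If $h<1$, this distribution is unique.
\end{thmA}

Here $\hat\chi$ is the $p$-adic avatar of $\chi$, the $E_v$ are explicit modified Euler factors, $\Omega_\infty$ and $\Omega_p$ are CM periods independent of $\pi$, and $\Omega_{\pi,\cR}$ is a single period for the whole region. See Theorem \ref{main} for the precise statement. At primes in $B^+\cup B^-$ the representation is arbitrary, and may be supercuspidal.

\begin{corB}
If $\cR$ is $p$-compatible and $\pi$ is ordinary at the primes in $B^0$, the values above are interpolated by a unique bounded measure.
\end{corB}

The hypothesis of Corollary B is the translation, to the automorphic side, of Panchishkin's condition for $\pi\otimes\chi$. So the corollary covers every twist for which a bounded $p$-adic $L$-function is predicted over such a field. For example, take a modular elliptic curve over a quartic CM field $F$, and suppose that $p=\fp_1\fp_2$ splits in the real subfield, with $\fp_1$ inert and $\fp_2$ split in $F$. If the curve is ordinary at $\fp_1$, we obtain bounded measures for two mixed regions, whatever the reduction above $\fp_2$.

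The proof pairs the cohomology class of $\pi$ with a product of two Eisenstein--Kronecker classes attached to two CM types that \emph{agree exactly on $\Sigma^0$}. The pairing computes $L(\frac12,\pi\otimes\chi)L(\frac12,\pi\otimes\xi)$, where $\xi$ is a fixed character in a complementary region. Locally, one factor is a Hecke integral and the other is a Godement--Jacquet integral, and a partial Fourier transform exchanges their roles. We may therefore decide place by place which role $\chi$ plays. At $B^\pm$, the congruences come from a formal torus. At $B^0$ the two abelian varieties need not be ordinary, but their $\fp$-divisible groups are isomorphic, and the congruences come from isogenies that mix the two factors.

Multiplying two Eisenstein series and dividing by an auxiliary $L$-value is an idea of Rankin and Shimura \cite{Shi}. The Eisenstein--Kronecker classes and their expansion on formal tori are due to Kings and Sprang \cite{KS}, following Bannai and Kobayashi \cite{BK}. Liu \cite{Liu} used them in Rankin--Selberg integrals. We describe them by Thom forms, in the spirit of Bergeron, Charollois and Garc\'ia \cite{BCG}. The algebraicity in Theorem A is closely related to the period relations of Jin, Li, Liu and Sun (see \cite{JLS} and \cite[\S1]{Liu}), and we claim no novelty for it. What is left open is described in Section \ref{sec:unique}.

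\subsection*{Structure of the paper}

Sections \ref{sec:notation} and \ref{sec:periods} fix notation and define the regions and periods. Sections \ref{sec:zeta} and \ref{sec:arch} treat the zeta integral and evaluate it at infinity. Section \ref{sec:EK} proves the integrality of the Eisenstein classes. Section \ref{sec:interp} turns this into congruences between $L$-values, and Section \ref{sec:dist} constructs the distribution. The results are collected in Section \ref{sec:main}.

\section{Notation, Hecke characters and automorphic forms}\label{sec:notation}

\subsection{Notation}

Fix a prime $p$ and an isomorphism $\C\cong\C_p$. Write $|\cdot|_p$ for the absolute value of $\C_p$, and $|\cdot|$ for normalised local or idelic absolute values. Let $F$ have degree $2q$, maximal CM subfield $F_{\rm CM}$, integers $\cO$, different $\fd$ and adeles $\A$. Each $\sigma\in\Sigma$ induces a prime $\fp\mid p$, and we write $\sigma\sim\fp$. A subset of $\Sigma$, or a function on $\Sigma$, is \emph{inflated} if it is pulled back from the embeddings of $F_{\rm CM}$.

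Let $\psi$ be the character of $\A/F$ with $\psi_v(x)=e^{2\pi i(x+\bar x)}$ for $v\mid\infty$. Put
\[
\sd(t)=\begin{pmatrix}t&0\\0&1\end{pmatrix},\qquad
\sn(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Global $L$-functions do not include Gamma factors. The symbol $\doteq$ means equality up to a non-zero constant that is independent of the varying character $\chi$ and of the level $n$ introduced in Section \ref{sec:interp}.

\subsection{Hecke characters}

All Hecke characters are algebraic: $\chi_\infty(z)=\prod_\sigma\sigma(z)^{r_\sigma(\chi)}$. The avatar
\[
\hat\chi(x)=\chi_f(x)\prod_\sigma\sigma(x_p)^{r_\sigma(\chi)}
\]
takes values in the $p$-adic units. If the conductor of $\chi$ divides $p^\infty$, then $\hat\chi$ is a locally analytic character of $\cG=\mathrm{Cl}_F(p^\infty)$.

\subsection{Automorphic forms}\label{sec:forms}

Let $V=\bigotimes_\sigma V_\sigma$, where $V_\sigma$ is the representation of $\GL_2$ of highest weight $(\lambda_\sigma,\lambda_\sigma-k_\sigma)$. We realise $V_\sigma$ on polynomials of degree at most $k_\sigma$ in $X=X_\sigma$, with
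\[
\sn(b)P=P(X+b),\qquad \sd(t)P=t^{\lambda_\sigma}P(X/t).
\]
We give $V$ the $p$-adic Gauss norm, which is invariant under $\GL_2(\cO\otimes\Z_p)$.

Let $\pi$ be cuspidal, and cohomological with coefficients in $V^*$. For an infinite place $v=\{\sigma,\bs\}$ put $V_v=V_\sigma\otimes V_{\bs}$. The first relative Lie algebra cohomology of $\pi_v\otimes V_v^*$ is a line. A generator is a map $Y\otimes P\mapsto W_{Y\otimes P}$ to the Whittaker model of $\pi_v$, where $P\in V_v$ and $Y$ is a tangent vector at the origin of $\GL_2(\C)/\C^\times U(2)$. It defines closed one-forms $\delta_v[P]$: the value of $\delta_v[P]$ at $g$, on the translate of $Y$, is $W_{Y\otimes g^{-1}P}(g)$.

Together with a finite Whittaker function $W_f$, the $\delta_v$ define a closed, rapidly decreasing, $V^*$-valued $q$-form $\delta$ on a locally symmetric space for $\GL_2/F$. By \cite{Bor} it has a class in compactly supported cohomology, whose Poincar\'e pairing with a closed form of moderate growth is given by integration. If $W_f$ is $\Qb$-valued, we may scale $\delta$ so that this class is defined over $\Qb$ \cite[\S8]{Hid94} and is $p$-integral.

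The \emph{index} of $\chi$ is $\mathbf j=(j_\sigma)$, where $j_\sigma=\lambda_\sigma+r_\sigma(\chi)$. Clozel's purity lemma, applied to all conjugates of $\pi$ \cite[Th\'eor\`eme 3.13, Lemme 4.9]{Clo}, shows that $(k_\sigma)$ is inflated and that $k_\sigma=k_{\bs}$. The central character of $\pi\otimes\chi$ has infinity type $(2j_\sigma-k_\sigma)$. By Weil's description of infinity types \cite{Wei}, the indices are therefore exactly the inflated vectors for which $j_\sigma+j_{\bs}-k_\sigma$ is independent of $\sigma$.

\section{$L$-functions and periods}\label{sec:periods}

\subsection{Critical regions}

At $v=\{\sigma,\bs\}$, the parameter of $\pi_v\otimes\chi_v|\cdot|^{1/2}$ is
\[
z^{j_\sigma+1}\bar z^{\,j_{\bs}-k_\sigma}\oplus z^{j_\sigma-k_\sigma}\bar z^{\,j_{\bs}+1}.
\]
Hence $L(\frac12,\pi\otimes\chi)$ is critical if and only if, at each $v$, either both of $j_\sigma,j_{\bs}$ lie in $[0,k_\sigma]$, or one is negative and the other exceeds $k_\sigma$.

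\begin{defn}
A \emph{region} is a partition $\cR=(\Sigma^-,\Sigma^0,\Sigma^+)$ of $\Sigma$ into inflated subsets with $\overline{\Sigma^+}=\Sigma^-$. A character lies in $\cR$ if $j_\sigma<0$ on $\Sigma^-$, $0\le j_\sigma\le k_\sigma$ on $\Sigma^0$, and $j_\sigma>k_\sigma$ on $\Sigma^+$. The region is \emph{$p$-compatible} if it comes from a partition $(B^-,B^0,B^+)$ of the primes above $p$.
\end{defn}

Fix a $p$-compatible region $\cR$. Let $\fX$ be the set of characters in $\cR$ of conductor dividing $p^\infty$. Write $\Sigma^\pm=\Sigma^+\cup\Sigma^-$ and $B^\pm=B^+\cup B^-$. Put $\cO_0=\prod_{\fp\in B^0}\cO_\fp$ and $F_0=\cO_0[1/p]$, and let $p_0$ be the idele equal to $p$ at $B^0$ and to $1$ elsewhere.

\subsection{Normalised $L$-values}

\begin{defn}
A \emph{finite slope refinement} of $\pi_\fp$ is a character $\alpha_\fp$ of $F_\fp^\times$ such that $\alpha_\fp|\cdot|^{1/2}\mathbf 1_{\cO_\fp}$ lies in the Kirillov model of $\pi_\fp$. Its \emph{slope} is
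\[
h_\fp=v_p(\alpha_\fp(p))+\sum_{\sigma\sim\fp}(\lambda_\sigma+\tfrac12).
\]
It is \emph{ordinary} if $h_\fp=0$.
\end{defn}

The slope is the valuation of an eigenvalue of the integrally normalised Hecke operator attached to $\sd(p)\in\GL_2(F_\fp)$, so $h_\fp\ge0$. Fix a refinement at each $\fp\in B^0$, and put $\alpha=\prod\alpha_\fp$ and $h=\sum h_\fp$.

For $\chi\in\fX$ put
\[
E_\infty(\chi)=\prod_{\sigma\in\Sigma^0}\frac{j_\sigma!}{(2\pi i)^{j_\sigma+1}}
\prod_{\sigma\in\Sigma^+}\frac{j_\sigma!\,(j_\sigma-k_\sigma-1)!}{(2\pi i)^{2j_\sigma-k_\sigma+1}} .
\]
Let $E_\fp(\chi)$ be the value at $s=\frac12$ of the entire function
\[
L(s,\pi_\fp\otimes\chi_\fp)^{-1}\cdot
\begin{cases}
1&\fp\in B^-,\\
\gamma(s,\alpha_\fp\chi_\fp,\psi_\fp)^{-1}&\fp\in B^0,\\
\gamma(s,\pi_\fp\otimes\chi_\fp,\psi_\fp)^{-1}&\fp\in B^+.
\end{cases}
\]
Finally, set $L^*(\pi,\chi)=E_\infty(\chi)\prod_{\fp\mid p}E_\fp(\chi)\cdot L(\frac12,\pi\otimes\chi)$.

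\subsection{CM periods}\label{sec:CM}

Choose an inflated set $\Phi_0$ with $\Sigma^0=\Phi_0\sqcup\overline{\Phi_0}$, and define two CM types
\[
\Phi_1=\Phi_0\cup\Sigma^-,\qquad\Phi_2=\Phi_0\cup\Sigma^+ .
\]
Put $\varepsilon_{i,\sigma}=1$ if $\sigma\in\Phi_i$, and $\varepsilon_{i,\sigma}=-1$ otherwise. With the complex structure $\Phi_i$, the torus $F_\infty/\cO$ is an abelian variety $A_{\Phi_i}$ over $\Qb$. The ring $\cO$ acts on it, and by transposition on its dual. Let $\ell_{i,\sigma}$ be the $\sigma$-eigenline of $\Lie A_{\Phi_i}$ if $\sigma\in\Phi_i$, and of $\Lie A_{\Phi_i}^\vee$ otherwise. We give each of these lines two bases.

\emph{Complex bases.} If $\sigma\in\Phi_i$, take $(2\pi i)^{-1}\partial/\partial z_\sigma$. Otherwise take the antilinear form $z_\sigma$. Here an antilinear form $w$ is identified with the tangent vector to $A^\vee_{\Phi_i}$ given by the multipliers $e^{-w(\lambda)}$.

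\emph{$p$-adic bases.} Let $R\subset\C_p$ be the ring of integers of a finite extension of $\widehat{\Q}_p^{\rm nr}$ over which both varieties have good reduction. We enlarge $R$ whenever necessary, and no bound below will depend on it.

Let $\sigma\sim\fp\in B^\pm$. If $\sigma\in\Phi_i$, then $A_{\Phi_i}[\fp^\infty]$ is multiplicative and $A^\vee_{\Phi_i}[\fp^\infty]$ is \'etale. We identify the character group of the former with $\fd_\fp^{-1}$ by $(x,u)\mapsto\psi_\fp(-xu)$. If $\sigma\notin\Phi_i$, then $A_{\Phi_i}[\fp^\infty]$ is \'etale, and $A^\vee_{\Phi_i}[\fp^\infty]$ is multiplicative with character group $\cO_\fp$. In both cases the linear form $\sigma$ on the character group is a basis of $\ell_{i,\sigma}\otimes\C_p$.

Let $\sigma\sim\fp\in B^0$. Both $\fp$-adic Tate modules are $\cO_\fp$, and the two Galois characters have the same Hodge--Tate weights. Their ratio has finite image \cite{Sen}, so we may assume that it is trivial. By Tate's theorem \cite{Tat}, the identity of $\cO_\fp$ then comes from an isomorphism
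\begin{equation}\label{eq:tate}
A_{\Phi_1}[\fp^\infty]\cong A_{\Phi_2}[\fp^\infty]=:\mathscr G_\fp
\end{equation}
over $R$. We take any bases of $\ell_{1,\sigma}\otimes\C_p$ and $\ell_{2,\sigma}\otimes\C_p$ that correspond under \eqref{eq:tate}.

\begin{defn}\label{def:periods}
Fix a $\Qb$-basis of $\ell_{2,\sigma}^{\varepsilon_{2,\sigma}}\otimes\ell_{1,\sigma}^{-\varepsilon_{1,\sigma}}$. Let $\Omega_{\infty,\sigma}\in\C^\times$ and $\Omega_{p,\sigma}\in\C_p^\times$ be the coordinates of the induced complex and $p$-adic bases. Put $\Omega_\infty^{\mathbf j}=\prod_\sigma\Omega_{\infty,\sigma}^{j_\sigma}$, and similarly for $\Omega_p^{\mathbf j}$.
\end{defn}

\subsection{An auxiliary character}\label{sec:xi}

Define $\mathbf l\in\Z^\Sigma$ by
\[
(l_\sigma,l_{\bs})=(k_\sigma+1,-1)\quad(\sigma\in\Phi_0),\qquad
(l_\sigma,l_{\bs})=(k_\sigma,0)\quad(\sigma\in\Sigma^+).
\]
By \S\ref{sec:forms}, this is the index of a character $\xi$, and $\pi\otimes\xi$ is unitary. The character $\xi$ is critical, and it is balanced exactly where $\cR$ is not. Rohrlich \cite{Roh} proved that every cuspidal representation of $\GL_2/F$ has a finite order twist whose $L$-function is non-zero at a prescribed point. We may therefore fix $\xi$ with
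\[
L(\tfrac12,\pi\otimes\xi)\ne0 .
\]
Since $\pi\otimes\xi$ is unitary and generic, its local $L$-factors and $\gamma$-factors are finite and non-zero at $\frac12$.

\section{A zeta integral with two characters}\label{sec:zeta}

Let
\[
H=\{(g,t,t')\in\GL_2\times\mathbb G_m\times\mathbb G_m:\ \det g=tt'\}.
\]
It acts on $2\times2$ matrices by $m\mapsto\sd(t)mg^{-1}$, and on Schwartz functions by
\[
(\omega(g,t,t')f)(m)=|t'|\,f(\sd(t)^{-1}mg).
\]
We write $x_1,x_2$ for the rows of $m$.

\subsection{The local integral}

Fix a place $v$ and omit it from the notation. At infinite places, Whittaker functions are $U(2)$-finite and Schwartz functions are polynomials times the Gaussian. Define, by meromorphic continuation in unramified twists of $\chi$ and $\xi$,
\begin{gather*}
W^\chi(g)=\int W(\sd(t)g)\chi(t)\,d^\times t,\\
Z(W,f;\chi,\xi)=\int_{\GL_2}f(g)\,W^\chi(g)\,\xi(\det g)|\det g|\,dg .
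\end{gather*}
The vector $\int f(g)\xi(\det g)|\det g|\,\pi(g)W\,dg$ lies in a fixed finite-dimensional space, and its coordinates are Godement--Jacquet integrals. By \cite{JL,GJ}, the quotient
\[
Z^\natural=Z\big/\bigl(L(\tfrac12,\pi\otimes\chi)L(\tfrac12,\pi\otimes\xi)\bigr)
\]
is therefore entire in both twists, and equals $1$ for unramified data.

Let $\mathcal F$ be the symplectic Fourier transform in the first row, for the self-dual measure:
\[
\mathcal Ff(x_1,x_2)=\int f(x,x_2)\,\psi(x_1Jx^{\rm t})\,dx .
\]

\begin{lem}\label{lem:sym}
We have $Z(W,f;\chi,\xi)=Z(W,\mathcal Ff;\xi,\chi)$.
\end{lem}

\begin{proof}
Where it converges, the left side is the integral over $H$ of
\[
W(g)\,(\omega(g,t,t')f)(1)\,\chi(t)\xi(t').
\]
Put $\Lambda_\psi(f)=\int f(\sn(b))\psi(b)\,db$. Integrating first over the upper unipotent group $N$ gives
\[
Z(W,f;\chi,\xi)=\int_{N\backslash H}W(g)\,\Lambda_\psi(\omega(g,t,t')f)\,\chi(t)\xi(t').
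\]
This is a Rankin--Selberg integral. By the Iwasawa decomposition, it converges absolutely whenever $\chi$ and $\xi$ both have large real part. Fourier inversion gives $\Lambda_\psi\circ\mathcal F=\Lambda_\psi$, and a change of variables gives
\begin{equation}\label{eq:swap}
\mathcal F\circ\omega(g,t,t')=\omega(g,t',t)\circ\mathcal F .
\end{equation}
Exchanging $t$ and $t'$ proves the lemma.
\end{proof}

\subsection{The global integral}

Let $\phi\in\pi$ have Whittaker function $\otimes W_v$, and let $f=\otimes f_v$. Put
\[
I(s)=\int_{H(F)\backslash H(\A)}\phi(g)\sum_{m\in M_2(F)}(\omega(g,t,t')f)(m)\ \chi(t)\xi(t')|t'|^s .
\]

\begin{prop}\label{prop:unfold}
Suppose that $\chi$ is critical and that some $f_v$ is supported on $\GL_2(F_v)$. For $\mathrm{Re}(s)\gg0$,
\[
I(s)\doteq L(\tfrac12,\pi\otimes\chi)L(\tfrac12+s,\pi\otimes\xi)\prod_{v\mid\infty}Z_v\prod_{v\nmid\infty}Z_v^\natural ,
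\]
where the local integrals are evaluated at $(W_v,f_v;\chi_v,\xi_v|\cdot|^s)$.
\end{prop}

\begin{proof}
Only invertible $m$ contribute. They form one $H(F)$-orbit, and the stabiliser of $1$ is $\{(\sd(a),a,1)\}$. Unfolding gives
\[
I(s)=\int_{\GL_2(\A)}f(g)\,\xi(\det g)|\det g|^{1+s}\int_{F^\times\backslash\A^\times}\phi(\sd(t)g)\chi(t)\,d^\times t\,dg .
\]
The inner integral converges absolutely, with moderate growth in $g$, so the unfolding is justified for large $\mathrm{Re}(s)$. It is Hecke's integral, and its factorisation gives the result.
\end{proof}

\section{Thom forms and the archimedean integrals}\label{sec:arch}

\subsection{Thom forms}

Let $\cX$ be the quotient of $H(F_\infty)$ by its standard maximal compact subgroup. It has dimension $5q$. A point $(g,t,t')$ defines two Hermitian metrics on $F_\infty^2$, namely $2\pi\|t^{-1}x\,g\|^2$ and $2\pi\|x\,g\|^2$. The central subgroup $\R_{>0}^2$ scales them independently. Put $\cX^1=\cX/\R_{>0}^2$.

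Give $F_\infty^2$ the complex structure $\Phi_i$. For $x\in F_\infty^2$, let $s=s_i(x)$ be the linear form dual to $x$ under the $i$th metric. Put
\[
\tau_i(x)=e^{-\langle x,s\rangle}\,ds^1\wedge\dots\wedge ds^{2q},\qquad
\tau(m)=\tau_1(x_1)\wedge\tau_2(x_2).
\]
These are closed forms on $\cX$.

Let $\cD_i$ be the polynomial ring in the entries of columns $u_{i,\sigma}$, for $\sigma\in\Phi_i$, and of rows $x_{i,\sigma}$, for $\sigma\notin\Phi_i$. It acts on functions of $x_i$: the column $u_{i,\sigma}$ acts as $(2\pi i)^{-1}\partial/\partial\sigma(x_i)$, and the row $x_{i,\sigma}$ acts by multiplication by the antiholomorphic coordinates $\sigma(x_i)$. Put $\cD=\cD_1\otimes\cD_2$. We arrange the four variables at $\sigma$ in a matrix $M_\sigma$:
\begin{equation}\label{eq:M}
\begin{array}{c|cccc}
\sigma\in&\Phi_0&\overline{\Phi_0}&\Sigma^+&\Sigma^-\\ \hline
M_\sigma&(u_1,\ u_2)&\begin{pmatrix}x_1\\x_2\end{pmatrix}&(Jx_1^{\rm t},\ u_2)&\begin{pmatrix}u_1^{\rm t}J\\x_2\end{pmatrix}
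\end{array}
\end{equation}
Put $G_\sigma=M_\sigma^{\varepsilon_{2,\sigma}}$. For $\chi$ in $\cR$, define $\bQ_\chi=\bigotimes_\sigma\bQ_\sigma$ by
\begin{equation}\label{eq:Q}
\bQ_\sigma=\frac1{\det M_\sigma}\cdot
\begin{cases}
(\det G_\sigma)^{r_\sigma(\xi)}\ G_\sigma\cdot X^{j_\sigma}&\sigma\in\Sigma^0,\\
(\det G_\sigma)^{r_\sigma(\chi)}\ G_\sigma\cdot X^{l_\sigma}&\sigma\in\Sigma^\pm.
\end{cases}
\end{equation}
The representation $V_\sigma\otimes\det^{r-1}$ is polynomial when $\lambda_\sigma+r>k_\sigma$, and the dual of $V_\sigma\otimes\det^{r+1}$ is polynomial when $\lambda_\sigma+r<0$. Hence $\bQ_\chi\in V\otimes\cD$.

\begin{lem}\label{lem:equiv}
(i) Translating the $V$-valued form $\bQ_\chi\tau(m)$ from the point $(g,t,t')$ to the origin, and applying $g^{-1}$ to its values, gives
\[
\chi_\infty(t)\,\xi_\infty(t')\,|t'|\cdot(\bQ_\chi\tau)(\sd(t)^{-1}mg).
\]
(ii) The polynomial $\bQ_\sigma$ is homogeneous in the variables of $\cD_1$ and in those of $\cD_2$. Up to constants independent of $\chi$, the degrees are $-\varepsilon_{1,\sigma}j_\sigma$ and $\varepsilon_{2,\sigma}j_\sigma$.
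\end{lem}

\begin{proof}
The element $(g,t,t')$ transforms the variables by
\[
x_1\mapsto tx_1g^{-1},\quad x_2\mapsto x_2g^{-1},\quad u_1\mapsto t^{-1}gu_1,\quad u_2\mapsto gu_2 .
\]
So $G_\sigma\mapsto gG_\sigma\sd(t)^{-1}$ for $\sigma\in\Sigma^0$, and $G_\sigma\mapsto gG_\sigma\sd(t')^{-1}$ for $\sigma\in\Sigma^\pm$. The product of the two forms $\bigwedge ds$ is multiplied by $\prod_{\Phi_1}\sigma(t'/t)\prod_{\Phi_2}\sigma(tt')$. Both statements follow from \eqref{eq:Q} and the identity $\sd(t)^{-1}X^j=t^{j-\lambda}X^j$.
\end{proof}

Fix $v=\{\sigma,\bs\}$. By part (i), the top degree form $\langle\delta_v,\bQ_v\tau_v(m)\rangle$ is an invariant volume form times
\[
\chi(t)\xi(t')\sum_aW_a(g)\,(\omega(g,t,t')f_a)(m)
\]
for finitely many $W_a$ and $f_a$. We put $Z_v(\chi)=\sum_aZ(W_a,f_a;\chi,\xi)$. Since $\chi$ and $\xi$ are critical, this sum is holomorphic in both twists near the point in question.

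\subsection{Evaluation}

Let $c(P)$ be the integral of $\delta_v[P]$ along the geodesic $\{\sd(y):y>0\}$.

\begin{lem}\label{lem:hida}
For $0\le a,b\le k_\sigma$, we have $c(X_\sigma^aX_{\bs}^b)=c(1)\,a!\,b!\,(2\pi i)^{-a-b}$, and $c(1)\ne0$.
\end{lem}

\begin{proof}
This is the archimedean part of Hida's integral formula (\cite[\S7]{Hid94}; see also \cite{BW}), from which we take the non-vanishing. We check the dependence on $a$ in our normalisation; $b$ is symmetric.

Use coordinates $\sn(z)\sd(y)$, and let $P=X_\sigma^aX_{\bs}^b$ with $a\ge1$. Since $\sn(z)^*\delta_v[P]=\psi(z)\delta_v[\sn(-z)P]$ and $\delta_v[P]$ is closed, along $z=0$ we have
\[
\delta_v[2\pi iP-\partial P/\partial X_\sigma](\partial_y)=\partial_y\bigl(\delta_v[P](\partial_z)\bigr).
\]
The Mellin transform of $\delta_v[P](\partial_z)$ against $y^{2s}$ is a Hecke integral of index $(a-1,b)$. It is therefore a polynomial times $\Gamma_\C(s+a)\Gamma_\C(s+b+1)$. So $\delta_v[P](\partial_z)$ tends to $0$ at both ends of the geodesic, and $2\pi i\,c(P)=c(\partial P/\partial X_\sigma)$.
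\end{proof}

\begin{prop}\label{prop:arch}
For $\chi$ in $\cR$, we have $\prod_{v\mid\infty}Z_v(\chi)\doteq E_\infty(\chi)$.
\end{prop}

\begin{proof}
\emph{Step 1: $\sigma\in\Phi_0$.} We use only that $l_\sigma>k_\sigma$ and $l_{\bs}<0$, and we show that, up to a constant depending only on Haar measures,
\begin{equation}\label{eq:arch}
Z_v(\chi)=c(X_\sigma^{j_\sigma}X_{\bs}^{j_{\bs}})\cdot\frac{l_\sigma!\,(l_\sigma-k_\sigma-1)!}{(-2\pi i)^{2l_\sigma-k_\sigma-2}} .
\end{equation}
Identify $F_v$ with $\C$ by $\sigma$. At $m=1$, the matrix with columns $s_1,s_2$ is
\[
S=2\pi\,gg^*\,\sd(t\bar t)^{-1}.
\]
We have $\tau_v(1)=e^{-\tr S}dS$, where $dS$ is the pullback of the holomorphic volume form of $M_2(\C)$. On this form, $M_\sigma$ acts as $-S/2\pi i$ and $M_{\bs}$ acts as $1$. Moreover $|t'|=\det(S/2\pi)$.

Let $\delta^\chi[P]$ be the closed form obtained from $\delta_v[P]$ by replacing each $W$ by $W^\chi$, and put $\delta^\chi_a=\delta^\chi[X_\sigma^aX_{\bs}^{j_{\bs}}]$. Let $\rho_{a,j_\sigma}$ be the matrix coefficients of $\rho=V_\sigma\otimes\det^{r_\sigma(\xi)-1}$ in the monomial basis. After twisting $\xi$ by $|\cdot|^s$ with $\mathrm{Re}(s)\gg0$, the number $Z_v(\chi)$ becomes the integral of
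\[
\sum_a\delta^\chi_a\wedge\eta_a,\qquad
\eta_a=\rho_{a,j_\sigma}(-S/2\pi i)\,e^{-\tr S}\det(S/2\pi)^s\,dS .
\]
Each summand is invariant under the flow $(\sd(y),y,1)$, $y>0$, and the integral is over the quotient of $\cX_v$ by $y\in e^{\Z}$.

The functions $S_{11}$, $S_{22}$ and $\det S$ are positive and invariant under the flow, and they define a proper map from this quotient to $\R_{>0}^3$. Let $\beta$ be a compactly supported smooth function of them. All three are pulled back from holomorphic functions on $M_2(\C)$, so $d\beta\wedge dS=0$. Thus each $\beta\eta_a$ is closed.

The flow multiplies $\delta_a^\chi$ by $y^{a-j_\sigma}$. If $a\ne j_\sigma$, Cartan's formula gives a primitive of $\delta^\chi_a$ that transforms in the same way, and Stokes' theorem gives $\int\delta^\chi_a\wedge\beta\eta_a=0$. If $a=j_\sigma$, the contraction of $\delta_a^\chi$ with the flow is constant. Evaluating at the origin shows that this constant is $c=c(X_\sigma^{j_\sigma}X_{\bs}^{j_{\bs}})$. So $\delta^\chi_a-\frac c2\,d\log(t\bar t)$ has an invariant primitive, and again contributes nothing. Letting $\beta\to1$, we are left with $c$ times the integral of $\eta_{j_\sigma}$ over the slice $t=1$.

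On this slice, $S$ runs over the positive Hermitian matrices. The operator $\int\rho(S)e^{-\tr S}\det(S)^s\,dS$ commutes with $U(2)$, so it is a scalar. We compute it on the highest weight vector, where the coefficient of $\rho(S)$ is $S_{11}^{k_\sigma}\det(S)^{l_\sigma-k_\sigma-1}$. In the coordinates $S_{11}$, $S_{12}$ and $\det(S)/S_{11}$, the integral is a universal constant times $\Gamma(l_\sigma+1+s)\Gamma(l_\sigma-k_\sigma+s)$. Since $\rho$ has degree $2l_\sigma-k_\sigma-2$, setting $s=0$ gives \eqref{eq:arch}.

\emph{Step 2: $\sigma\in\Sigma^+$.} Now $\tau_1$ has type $\bs$ and $\tau_2$ has type $\sigma$. For a positive Hermitian matrix $D$ and a polynomial $P$,
\[
\int P(x^*)\,e^{-2\pi xDx^*}\psi(xu)\,dx=\det(D)^{-1}P(iD^{-1}u)\,e^{-2\pi u^*D^{-1}u}.
\]
Take $P(x^*)=\bigwedge^2(dD\cdot x^*)$. The factor before the exponential on the right is then $-\bigwedge^2(d(D^{-1})u)$. Since $D^{-1}J=J\bar D/\det D$, it follows that $\mathcal F\tau_1$ is minus the Thom form of type $\sigma$ for the metric $2\pi\|t'^{-1}x\,g\|^2$.

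Moreover, $\mathcal F$ carries the operators $Jx_1^{\rm t}$ and $u_1^{\rm t}J$ to $u_1$ and $x_1$. So, up to sign, $\mathcal F(\bQ_v\tau_v)$ is the form of Step 1 with $(\chi,t)$ and $(\xi,t')$ exchanged. By Lemma \ref{lem:sym}, formula \eqref{eq:arch} holds with $\mathbf j$ and $\mathbf l$ exchanged.

In both steps, Lemma \ref{lem:hida} now gives the required factor of $E_\infty(\chi)$.
\end{proof}

\section{Eisenstein--Kronecker classes}\label{sec:EK}

The first three subsections are a variant of the theory of \cite{KS,BK}. We give proofs, as we need the exact form of the statements. The new input is Proposition \ref{prop:integral}.

\subsection{Schwartz functions and the Poincar\'e bundle}

Let $A=E/\Lambda$ be a complex abelian variety with an action of $\cO$, and let $\sP$ be its Poincar\'e bundle. A torsion point of $A\times A^\vee$ is a pair $(x,y)$, where $x\in\Lambda_\Q/\Lambda$ and $y$ is a finite order character of $\Lambda$. Over the formal neighbourhood of $y$, local sections of $\sP$ are functions $\vartheta(z,w)$, holomorphic in $z\in E$ and formal in the antilinear form $w$, such that
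\[
\vartheta(z+\lambda,w)=y(\lambda)^{-1}e^{-w(\lambda)}\vartheta(z,w).
\]

Say that a Schwartz function $f$ on $\widehat\Lambda\otimes\Q$ has \emph{type $(x,y)$} if it is supported on $x+\widehat\Lambda$ and satisfies $f(z+\lambda)=y(\lambda)f(z)$. Every Schwartz function is a finite sum of such functions. For $\vartheta$ in the completed stalk of $\sP$ at $(x,y)$, the power series
\[
\vartheta_f(z,w)=f(\tilde x)\,e^{w(\tilde x)}\,\vartheta(\tilde x+z,w)
\]
does not depend on the lift $\tilde x\in\Lambda_\Q$ of $x$. For a differential operator $Q\in\mathrm{Sym}(\Lie A\oplus\Lie A^\vee)$, put
\[
\langle\vartheta,f\otimes Q\rangle=(Q\vartheta_f)(0,0).
\]

\begin{lem}\label{lem:jets}
Suppose that the integer $N$ kills $x$ and $y$.
\begin{itemize}
\item[(i)] Let $a\in\cO$ be non-zero with $a\equiv1\bmod N^2$. The canonical isomorphism $(a\times1)^*\sP\cong(1\times a)^*\sP$ induces an operator $[a]$ on the completed stalk, and $([a]\vartheta)_f(z,w)=\vartheta_f(az,w\circ a^{-1})$.
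\item[(ii)] Suppose that the non-zero values of $f$ are roots of unity. Then $f\otimes1$ is a basis of the dual of the fibre $\sP_{x,y}$, over any normal subring of $\C$ over which the abelian scheme, the points and these values are defined.
\end{itemize}
\end{lem}

\begin{proof}
The operator in (i) is $\vartheta(z,w)\mapsto\vartheta(az,w\circ a^{-1})$, and $f(a\tilde x)=f(\tilde x)$. In (ii), the $N$th power of $f\otimes1$ is a root of unity times the canonical trivialisation of $\sP_{x,y}^{\otimes N}\cong\sP_{x,0}$.
\end{proof}

Now let $\Lambda_i\subset F^2$ be a lattice, and let $A_i=\Lambda_i\otimes_\cO A_{\Phi_i}$. The complex bases of \S\ref{sec:CM} identify $\cD_i$ with $\mathrm{Sym}(\Lie A_i\oplus\Lie A_i^\vee)$, and so give $\cD_i$ a $\Qb$-structure. Each $\sigma$ occurs in just one of the two Lie algebras. So the operators $[a]$ act by distinct characters on different multidegrees, and they split the filtration by order of vanishing. By Lemma \ref{lem:jets}, the functional $f\otimes Q$ is therefore defined over $\Qb$ whenever $f$ and $Q$ are.

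\subsection{The classes}

Let $\Gamma\subset H(F)$ be a torsion-free arithmetic group preserving $\Lambda_i$, under the action on the $i$th row. It acts freely and properly on the contractible manifold $\cX^1$. Put $A_i^\circ=(A_i\smallsetminus0)\times(A_i^\vee\smallsetminus0)$. Let $\omega_{A_i}$ be the line of invariant top forms, with standard complex basis $dz$.

\begin{prop}\label{prop:class}
Over $\Qb$ and over $R$, there are canonical and compatible classes
\[
\kappa_i\in H^{2q-1}_\Gamma(A_i^\circ,\sP\otimes\omega_{A_i}).
\]
Restrict $\kappa_i$ to the infinitesimal neighbourhoods of a finite $\Gamma$-stable set of torsion points of $A_i^\circ(\C)$. Up to a non-zero constant depending only on $q$, the result is represented by the form on $\cX^1$ whose pairing with $f\otimes Q$ is
\[
\int_{\R_{>0}}\ \sum_{x\in F^2}f(x)\,Q\tau_i(x)\otimes dz .
\]
The integral is along the scaling of the $i$th metric.
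\end{prop}

\begin{proof}
Omit $i$. A non-trivial line bundle in $\mathrm{Pic}^0$ has no cohomology \cite[\S8]{Mum}, so $\sP$ has none on $A\times(A^\vee\smallsetminus0)$. Hence $H^n(A^\circ,\sP\otimes\omega_A)$ is the local cohomology in degree $n+1$ along $0\times(A^\vee\smallsetminus0)$. It vanishes for $n<2q-1$. For $n=2q-1$ it contains the fundamental class, because $\sP$ is rigidified along this locus. This class is $\Gamma$-invariant. By the vanishing in lower degrees, it lifts uniquely to equivariant cohomology, and this lift is $\kappa$.

By GAGA, the same characterisation holds on the product of $(A\smallsetminus0)^{\rm an}$ with infinitesimal neighbourhoods of non-zero torsion points $y$. Let $z\in E$ vary, and define $\tau(z)$ using $d_\cX+\bar\partial_z$ in place of $d$. Consider
\[
\mathcal K=\int_{\R_{>0}}\sum_{\lambda\in\Lambda}y(\lambda)e^{w(\lambda)}\tau(z+\lambda)\otimes dz,
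\]
coefficient by coefficient in $w$. The sum decays exponentially as the metric grows, because $z\notin\Lambda$. By Poisson summation it also does so as the metric shrinks, because $y$ is non-trivial. Thus $\mathcal K$ is a $\Gamma$-invariant $\sP\otimes\omega_A$-valued form, closed under $d_\cX+\bar\partial_z$, and it defines an equivariant class.

For a fixed metric and $z$ near $0$, the form $\mathcal K$ differs by a smooth form from $\int\tau(z)\otimes dz$. Up to a constant, the latter is the Bochner--Martinelli kernel, which represents the fundamental class. So $\mathcal K$ represents a fixed multiple of $\kappa$. Its holomorphic Taylor expansion at a point of type $(x,y)$ is
\[
\mathcal K_f(z,w)=\int_{\R_{>0}}\sum_{x'\in F^2}f(x')\,e^{w(x')-\langle z,s(x')\rangle}\tau(x')\otimes dz,
\]
and applying $Q$ gives the formula.
\end{proof}

For a Schwartz function $f$ on $M_2(\A_f)$ and $Q\in\cD$, put
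\[
\Eis(f\otimes Q)=\int_{\R_{>0}^2}\sum_{m\in M_2(F)}f(m)\,Q\tau(m).
\]
We use this only when $f$ is a sum of products $f_1\otimes f_2$, with $f_i$ of a type in $A_i^\circ$. These $(4q-2)$-forms on $\cX^1$ then represent $\kappa_1\cup\kappa_2$. In particular, after multiplication by one fixed constant, their classes are algebraic when $f$ and $Q$ are.

\subsection{The primes in $B^\pm$}

For a polynomial $Q$, let $Q^{(p)}\in\cD$ be the element obtained by reading its variables in the $p$-adic bases instead of the complex ones.

Assume that $\Lambda_{i,\fp}=\cO_\fp^2$ for $\fp\in B^\pm$. Split the formal group over $R$ as $\hat A_i=\hat A_i^0\times\hat A_i^\pm$ according to the primes, and do the same for the dual. Then $\mathbb T_i=\hat A_i^\pm\times\hat A_i^{\vee,\pm}$ is a formal torus. Its character group $T_i$ is a product over $\fp\in B^\pm$. The factor at $\fp$ consists of columns $u\in(\fd_\fp^{-1})^2$ if the embeddings at $\fp$ lie in $\Phi_i$, and of rows $x\in\cO_\fp^2$ otherwise.

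For a locally constant function $e$ on $T_i$, let $\check e$ be the Schwartz function obtained by extending by zero and applying $\int(\,\cdot\,)\psi(xu)\,du$ in each column variable. The measure gives the lattice volume $1$.

\begin{lem}\label{lem:torus}
Let $(x,y)$ be a torsion point whose annihilator is prime to $B^\pm$, and put $\fS=(x+\hat A_i^0)\times(y+\hat A_i^{\vee,0})$. There is a canonical isomorphism
\[
\sP(\fS\times\mathbb T_i)\cong\sP(\fS)\,\widehat\otimes\,\mathrm{Meas}(T_i,R).
\]
Let $f$ have type $(x,y)$, let $Q_0\in\cD_i$ involve only $\Sigma^0$, and let $Q$ be a polynomial in the variables at $\Sigma^\pm$. Pairing with $f\otimes Q_0$ and integrating $eQ$ on the right corresponds to pairing with $f'\otimes Q_0Q^{(p)}$ on the left. Here $f'$ is $f$ with its $B^\pm$-component replaced by $\check e$.
\end{lem}

\begin{proof}
Let $(x_0,y_0)\in\fS$ and $(x',y')\in\mathbb T_i$ be points over an artinian $R$-algebra. They are torsion. The annihilators of $x'$, of $y'$ and of $(x_0,y_0)$ are pairwise coprime, because at each $\fp\in B^\pm$ one of the two formal groups is trivial. Choose $a\in\cO$ that kills $x'$ and fixes the other three points. Then
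\[
\sP_{x_0+x',\,y_0+y'}=\sP_{x_0+x',\,a(y_0+y')}\cong\sP_{x_0,\,y_0+y'} .
\]
We remove $y'$ in the same way.

If the congruences on $a$ are imposed modulo the squares of the annihilators, this isomorphism does not depend on $a$. Indeed, it is additive in $a$. For a product of two elements that kill all the points, it factors through $\sP_{0,0}$ and respects the rigidifications. So $\sP$ is canonically pulled back from $\fS$. Since functions on $\mathbb T_i$ are measures on $T_i$, we obtain the isomorphism.

For the second statement, we may assume that $e$ is the character of $T_i$ given by a torsion point $(x',y')$ of $\mathbb T_i$. Integrating $eQ$ then means applying $Q^{(p)}$ and evaluating at $(x',y')$, and $f'$ has type $(x+x',y+y')$. We must compare the trivialisations $\vartheta_{f'}$ and $\vartheta_f$ near these two points, in characteristic $0$.

Their ratio is a power series in $(z,w)$. By Lemma \ref{lem:jets}(i), it is invariant under all $a$ in a congruence class, so it is constant. On the fibre, the isomorphism above is $\vartheta(z)\mapsto\vartheta(az)$. It replaces a local factor $\mathbf 1_{x'+\cO_\fp^2}$ or $y'\mathbf 1_{\cO_\fp^2}$ of $f'$ by $\mathbf 1_{\cO_\fp^2}$, and leaves the other factors unchanged. So the constant is $1$.
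\end{proof}

Put $T=T_1\times T_2$. By \eqref{eq:M}, we view its elements as matrices $M=(M_\fp)_{\fp\in B^\pm}$, so that $T\supset\prod M_2(\cO_\fp)$. Fourier inversion gives
\begin{equation}\label{eq:check}
\mathcal F\check e\doteq e\quad(\fp\in B^-),\qquad
\mathcal F\check e\,(m)\doteq\int e(M)\psi(\tr mM)\,dM\quad(\fp\in B^+).
\end{equation}

\subsection{The primes in $B^0$}

Fix positive integers $c$, $d$ and $N$, with $p\nmid N$, and put $K_0=1+p^cM_2(\cO_0)$. Consider the following data.
\begin{itemize}
\item A Schwartz function $f^p=f_1\otimes f_2$ away from $p$, whose non-zero values are roots of unity. Each $f_i$ has type $(x_i,y_i)$ for some lattice, where $x_i$ and $y_i$ are non-zero and killed by $N$.
\item An element $g\in\GL_2(F_0)$.
\item A torsion-free arithmetic group $\Gamma\subset H(F)\cap H(\cO\otimes\Z_p)$ that preserves these lattices, the $f_i$, and the set $gK_0$.
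\item A finite sum $\bt=\sum_aP_a\otimes e_a\otimes Q_a$. Here $P_a\in V$, the function $e_a$ is locally constant on $T$, and $Q_a$ is a polynomial of degree at most $d$ in the variables at $\Sigma^0$. We assume that $\bt$ is $\Gamma$-invariant after twisting by $\det\Lie(A_1\times A_2)$.
\end{itemize}
Regard $\bt$ as a $V$-valued function of $M\in T$ and of the matrices $M_\sigma$ for $\sigma\in\Sigma^0$, by setting $M_\sigma=\sigma(M)$ for $\sigma\in\Sigma^\pm$. Let $\|\bt\|_g$ be its supremum over $M\in T$ and
\begin{equation}\label{eq:disc}
M_\sigma\in M_2(\cO_{\C_p})\,\sigma(g)^{-1}\quad(\sigma\in\Phi_0),\qquad
M_\sigma\in\sigma(g)\,M_2(\cO_{\C_p})\quad(\sigma\in\overline{\Phi_0}).
\end{equation}

\begin{prop}\label{prop:integral}
The class in $H^{4q-2}(\Gamma,V)$ of
\[
\sum_aP_a\otimes\Eis\bigl(f^p\,\mathbf 1_{gK_0}\,\check e_a\otimes Q_a^{(p)}\bigr)
\]
comes from the ball in $V$ of radius
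\[
C\,\|\bt\|_g\prod_{\sigma\in\Phi_0}|\sigma(\det g)|_p^{-2}.
\]
The constant $C$ may depend on $c,d,N$, but not on $f^p,g,\Gamma$ or $\bt$.
\end{prop}

\begin{proof}
\emph{Step 1: an isogeny.} Let $\Lambda'\subset M_2(F)$ be the given lattice away from $p$, and let it be $M_2(\cO_\fp)$ at $B^\pm$ and $p^cgM_2(\cO_0)$ at $B^0$. Let $\Lambda_1\oplus\Lambda_2\subset\Lambda'$ be obtained by replacing the last component by $p^nM_2(\cO_0)$, for large $n$. Both lattices are $\Gamma$-stable. They give an isogeny of abelian schemes over $R$,
\[
\nu:A_1\times A_2\longrightarrow A' .
\]
The function $f'=f^p\mathbf 1_{gK_0}\prod_{B^\pm}\mathbf 1_{M_2(\cO_\fp)}$ has a single type $(x',y')$ for $\Lambda'$, and this point is killed by $Np^c$. Put $\fS'=(x'+\hat A'^{\,0})\times(y'+\hat A'^{\vee,0})$.

The points $x_i$ and $y_i$ have order prime to $p$, so they remain non-zero in the special fibre. Hence the formal neighbourhoods of their translates by $p$-power torsion map to $A_i^\circ$. Restrict $\kappa_i$ to a finite $\Gamma$-stable union of translates by $B^0$-torsion, large enough to cover $\nu^{-1}(x')$. Apply Lemma \ref{lem:torus}, and take the cup product of the two classes.

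We have $(1\times\nu^\vee)^*\sP\cong(\nu\times1)^*\sP'$. So we may pull back along $\nu^\vee$, and then apply the trace map on top forms for the finite flat map $\nu$. This gives a class in
\[
H^{4q-2}\bigl(\Gamma,\ \sP'(\fS')\otimes\omega_{A'}\,\widehat\otimes\,\mathrm{Meas}(T,R)\bigr).
\]
In characteristic $0$ the trace is the sum over $\nu^{-1}(x')$. This corresponds to writing $f'$ as the sum of its restrictions to the cosets of $\widehat\Lambda_1\oplus\widehat\Lambda_2$. By Proposition \ref{prop:class} and Lemma \ref{lem:torus}, the class in the statement is, up to a fixed constant, the image of this class under the $\Gamma$-map to $V$ defined by $f'$, $\bt$ and $dz$. It remains to bound this map.

\emph{Step 2: denominators.} Let $Q$ be an integral element of degree at most $d$ in the symmetric algebra of $\Lie\hat A'^{\,0}\oplus\Lie\hat A'^{\vee,0}$, homogeneous at each $\sigma$. By Lemma \ref{lem:jets}(ii), there is an integral functional on $\sP'(\fS')$ that agrees with $f'\otimes Q$ up to terms of lower order.

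Since $\Phi_1$ and $\Phi_2$ agree on $\Sigma^0$, each $\sigma\in\Sigma^0$ occurs in just one of these two Lie algebras. So we may fix $a\equiv1\bmod(Np^c)^2$ whose eigenvalues on the multidegrees of total degree at most $d$ are distinct. The operator $[a]$ is integral, and $a$ depends only on $c,d,N$. Projection to an eigenspace is a fixed polynomial in $[a]$, and it carries our functional to $f'\otimes Q$. Thus $f'\otimes Q$ has norm bounded in terms of $c,d,N$.

\emph{Step 3: Lie algebras.} By \eqref{eq:tate}, we have $A'[\fp^\infty]=\Lambda'_\fp\otimes_{\cO_\fp}\mathscr G_\fp$ for $\fp\in B^0$. The two Lie algebras at $\fp$ are therefore
\[
\Lambda'_\fp\otimes_{\cO_\fp}\Lie\mathscr G_\fp\qquad\text{and}\qquad
\mathrm{Hom}_{\cO_\fp}(\Lambda'_\fp,\Lie\mathscr G_\fp^\vee).
\]
Up to bounded factors, they consist of the linear forms in the $p$-adic variables that are integral on \eqref{eq:disc}. For the same reason, $\det\Lie A'$ is $\prod_{\Phi_0}\sigma(\det g)^2$ times a fixed lattice.

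Expand $\bt$ in monomials in integral coordinates on \eqref{eq:disc}. The coefficients are functions on $T$ bounded by $\|\bt\|_g$, and they are integrated against integral measures. Step 2 now gives the bound.
\end{proof}

\section{Interpolation of $L$-values}\label{sec:interp}

Let $\fX_n\subset\fX$ be the set of characters that are trivial on $1+p^n\cO_0$. Throughout, $n\ge2$ is large enough that $\alpha$ is trivial on this group.

\subsection{Test data}

Choose $\Qb$-valued Whittaker functions as follows.
\begin{itemize}
\item For $v\nmid p$, take a translate of the new vector with $W_v^\chi(1)=L(\frac12,\pi_v\otimes\chi_v)$ for all unramified $\chi_v$.
\item For $\fp\in B^0$, take $W_\fp(\sd(t))=\alpha_\fp(t)|t|^{1/2}\mathbf 1_{\fd_\fp^{-1}}(t)$.
\item For $\fp\in B^\pm$, take $W_\fp(\sd(t))=\xi_\fp(t)^{-1}\mathbf 1_{\cO_\fp^\times}(t)$.
\end{itemize}
These do not depend on $\chi$, and they determine the form $\delta$ of \S\ref{sec:forms}.

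Fix distinct primes $\fq,\fq'\nmid p$. Choose an ideal $\fn$, with $p$-part $(p^c)$, that is divisible by $p\fq\fq'\fd$ and by the conductor of $\xi$. We take it so divisible that the principal congruence subgroup $K\subset\GL_2(\widehat\cO)$ of level $\fn$ is neat and fixes $W_f$. Put $g_n=\sn(-1)\sd(p^n)\in\GL_2(F_0)$.

For $\chi\in\fX_n$, define a function on $T$ by
\[
e_\chi(M)=\prod_{\fp\in B^+}\mathbf 1_{K_\fp}(M_\fp)\chi_\fp(\det M_\fp)\prod_{\fp\in B^-}\mathbf 1_{K_\fp}(M_\fp)\chi_\fp(\det M_\fp)^{-1}.
\]
Put $f=f^p\,\mathbf 1_{g_nK_0}\,\check e_\chi$, where the factors of $f^p$ are
\[
f_v(m)=\begin{cases}
\mathbf 1_{M_2(\cO_v)}(m)&v\nmid\fn,\\
\mathbf 1_{K_v}(m)&v\mid\fn,\ v\ne\fq',\\
\psi(\tr m)\,\mathbf 1_{(\fn\fd)^{-1}M_2(\cO_v)}(m)&v=\fq'.
\end{cases}
\]
The factor at $\fq$ makes the points $x_1,x_2$ non-zero, and the factor at $\fq'$ makes $y_1,y_2$ non-zero. At infinity, we use the data $W_a,f_a$ of Section \ref{sec:arch}.

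As in Proposition \ref{prop:class}, the resulting theta series decays rapidly in both scaling variables, with moderate growth on Siegel sets. So $I(s)$ is entire. We write $I_n(\chi)$ for its value at $s=0$.

\begin{prop}\label{prop:value}
For $\chi\in\fX_n$, we have $I_n(\chi)\doteq(\xi\alpha|\cdot|^{3/2})(p_0)^n\,L^*(\pi,\chi)$.
\end{prop}

\begin{proof}
By Propositions \ref{prop:unfold} and \ref{prop:arch}, and the choice of $\xi$, it suffices to compute $Z_v^\natural$ for $v\mid\fn$. We use the Godement--Jacquet functional equation \cite{GJ} in the following form. If $f(m)=\int e(M)\psi(\tr mM)\,dM$ and $e=\mathbf 1_{K_v}\cdot(\eta\circ\det)$, then
\begin{equation}\label{eq:GJ}
\int f(g)\,\eta(\det g)|\det g|\,\pi(g)W_v\,dg\doteq\gamma(\tfrac12,\pi_v\otimes\eta,\psi)^{-1}W_v ,
\end{equation}
with a constant independent of the character $\eta$.

If $v\nmid p$ and $v\ne\fq'$, then $Z_v\doteq W_v^\chi(1)$, so $Z_v^\natural\doteq1$. At $\fq'$ the same holds by \eqref{eq:GJ} with $\eta=\xi$.

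Let $\fp\in B^\pm$. By Lemma \ref{lem:sym}, $Z_\fp=Z(W_\fp,\mathcal F\check e_\chi;\xi,\chi)$, and $W_\fp^\xi(1)\doteq1$. By \eqref{eq:check}, this is a non-zero constant for $\fp\in B^-$. For $\fp\in B^+$, it is a constant times $\gamma(\frac12,\pi_\fp\otimes\chi_\fp,\psi)^{-1}$, by \eqref{eq:GJ}. So $Z_\fp^\natural\doteq E_\fp(\chi)$ in both cases.

For $\fp\in B^0$, we have $Z_\fp\doteq(\xi_\fp|\cdot|)(p)^n\,W_\fp^\chi(g_n)$, and
\[
W_\fp^\chi(g_n)=(\alpha_\fp|\cdot|^{1/2})(p)^n\int_{p^{-n}\fd_\fp^{-1}}\psi(-t)\,\alpha_\fp\chi_\fp(t)\,|t|^{1/2}\,d^\times t .
\]
The conductor of $\alpha_\fp\chi_\fp$ divides $p^n$. By Tate's functional equation, the last integral is therefore a constant times $\gamma(\frac12,\alpha_\fp\chi_\fp,\psi)^{-1}$.
\end{proof}

\subsection{Algebraicity and congruences}

Let $\cA_n$ be the $\C_p$-span of the $\hat\chi$ with $\chi\in\fX_n$, and let $\cA=\bigcup\cA_n$. Write $\|\cdot\|$ for the supremum norm on $\cG$.

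\begin{thm}\label{thm:cong}
There is $\Omega_{\pi,\cR}\in\C^\times$ such that $L^*(\pi,\chi)/(\Omega_{\pi,\cR}\Omega_\infty^{\mathbf j})\in\Qb$ for all $\chi\in\fX$. Let $\mu$ be the linear form on $\cA$ given by
\[
\mu(\hat\chi)=\Omega_p^{\mathbf j}\cdot\frac{L^*(\pi,\chi)}{\Omega_{\pi,\cR}\,\Omega_\infty^{\mathbf j}} .
\]
Then there is a constant $C$ such that $|\mu(\varphi)|_p\le Cp^{nh}\|\varphi\|$ for all $n$ and all $\varphi\in\cA_n$.
\end{thm}

\begin{proof}
\emph{Step 1: a cup product.} Let $U_n\subset H(\widehat\cO)$ be defined by $g\in K$ and $t\equiv1\bmod\fn p_0^n$. Its volume is a constant times $|p_0|^n$. It fixes $f^p$. It also preserves $g_nK_0$, because
\[
g_n^{-1}\sd(t)g_n=\begin{pmatrix}t&(1-t)/p^n\\0&1\end{pmatrix}\in K_0 .
\]
By \eqref{eq:swap} and \eqref{eq:check}, it acts on $\check e_\chi$ by $\chi(t)^{-1}$. So the integrand of $I_n(\chi)$ is $U_n$-invariant.

By weak approximation, choose representatives $\gamma_\iota=(g_\iota,t_\iota,t'_\iota)$ of $H(F)\backslash H(\A_f)/U_n$ that are trivial at the primes dividing $\fn$. Put $\Gamma_\iota=H(F)\cap\gamma_\iota U_n\gamma_\iota^{-1}$ and $f_\iota(m)=f(\sd(t_\iota)^{-1}mg_\iota)$. Let $\delta_\iota$ be the pullback of $\delta$ to $\Gamma_\iota\backslash\cX^1$. By the unit theorem this pullback is along a proper map, so $\delta_\iota$ has an algebraic and $p$-integral class with compact support.

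By Lemma \ref{lem:equiv}(i) and Proposition \ref{prop:value},
\begin{equation}\label{eq:cup}
L^*(\pi,\chi)\doteq(\xi\alpha|\cdot|^{1/2})(p_0)^{-n}\sum_\iota u_\iota\,\hat\chi(t_\iota)
\int_{\Gamma_\iota\backslash\cX^1}\bigl\langle\delta_\iota,\Eis(f_\iota\otimes\bQ_\chi)\bigr\rangle .
\end{equation}
Here $u_\iota=\xi(t'_\iota)|t'_\iota|$ is an algebraic $p$-adic unit. The element $e_\chi\otimes\bQ_\chi$ is $\Gamma_\iota$-invariant in the sense of Proposition \ref{prop:integral}. This follows from Lemma \ref{lem:equiv}(i), since $\chi$ and $\xi|\cdot|$ are trivial on $F^\times$. So each integral in \eqref{eq:cup} is a Poincar\'e pairing of classes of degrees $q$ and $4q-2$.

\emph{Step 2: periods.} By Lemma \ref{lem:equiv}(ii) and Definition \ref{def:periods}, $\bQ_\chi/\Omega_\infty^{\mathbf j}$ is a fixed multiple of an element defined over $\Qb$, and
\[
\bQ_\chi^{(p)}\doteq(\Omega_p^{\mathbf j}/\Omega_\infty^{\mathbf j})\,\bQ_\chi .
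\]
The first fact, together with \eqref{eq:cup}, gives algebraicity. By the second, $\mu(\hat\chi)$ is given, up to a fixed constant, by the right side of \eqref{eq:cup} with $\bQ_\chi^{(p)}$ in place of $\bQ_\chi$.

\emph{Step 3: the estimate.} Let $\varphi=\sum c_\chi\hat\chi\in\cA_n$, and put
\[
\bt_\iota=\sum_\chi c_\chi\,\hat\chi(t_\iota)\,e_\chi\otimes\bQ_\chi .
\]
This function is supported where $M_\fp\in K_\fp$ for all $\fp\in B^\pm$. For such $M$, let $z$ be the idele equal to $\det M_\fp$ at $B^+$, to $\det M_\fp^{-1}$ at $B^-$, and to $1$ elsewhere.

By \eqref{eq:Q}, the factors of $e_\chi\bQ_\chi$ at $\Sigma^\pm$ contribute $\hat\chi(z)$ times an integral vector that is independent of $\chi$. The factors at $\Sigma^0$ are obtained by applying to $\prod X_\sigma^{j_\sigma}$ the operator
\[
\mathsf D=\bigotimes_{\sigma\in\Sigma^0}(\det M_\sigma)^{-1}(\det G_\sigma)^{r_\sigma(\xi)}G_\sigma ,
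\]
which is also independent of $\chi$. So $\bt_\iota$ is an integral vector tensored with $\mathsf DP$, where
\[
P=\sum_\chi c_\chi\,\hat\chi(t_\iota z)\prod_{\sigma\in\Sigma^0}X_\sigma^{j_\sigma}.
\]
At $X_\sigma=\sigma(b)$ with $b\in1+p^n\cO_0$, the value of $P$ is $\varphi(t_\iota zb)\prod\sigma(b)^{\lambda_\sigma}$. On polynomials of bounded degree, the Gauss norm is equivalent to the supremum norm on $\cO_0$. Hence $P(1+p^nX)$ has Gauss norm at most $C\|\varphi\|$.

Now $g_n^{-1}P=p^{-n\sum\lambda_\sigma}P(1+p^nX)$, where from here on all sums are over $\Sigma^0$. On the domain \eqref{eq:disc} for $g=g_n$, we can write
\[
\mathsf D=p^{\,n\sum(\varepsilon_{2,\sigma}-r_\sigma(\xi))}\ \mathsf D'\,g_n^{-1},
\]
where $\mathsf D'$ is the same polynomial operator evaluated at integral matrices, and so is integral. The additional factor in Proposition \ref{prop:integral} is $|p^{-n\sum(1+\varepsilon_{2,\sigma})}|_p$. That proposition applies with the same $c,d,N$ for all $\iota$ and $n$. Since $\delta_\iota$ is integral, we obtain
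\[
|\mu(\varphi)|_p\le C\|\varphi\|\cdot\Bigl|(\xi\alpha|\cdot|^{1/2})(p_0)\ p^{\sum(r_\sigma(\xi)+1+\lambda_\sigma)}\Bigr|_p^{-n}.
\]
Finally, $\xi(p_0)p^{\sum r_\sigma(\xi)}=\hat\xi(p_0)$ is a unit, and what remains has valuation
\[
v_p(\alpha(p_0))+\sum(\lambda_\sigma+\tfrac12)=h .\qedhere
\]
\end{proof}

\section{Construction of the distribution}\label{sec:dist}

If $h=0$, Theorem \ref{thm:cong} already gives a measure. In general we need a norm that measures smoothness only in the directions of $\cO_0^\times$.

For $y\in p^m\cO_0\smallsetminus p^{m+1}\cO_0$, put $|y|=p^{-m}$. For a locally analytic function $\varphi$ on $\cG$ and $a\in\cG$, let $\Tay_a\varphi$ be the Taylor polynomial of degree $\lfloor h\rfloor$ of $y\mapsto\varphi(a\exp y)$ at $0$. Put
\[
\|\varphi\|_h=\max\Bigl\{\ \sup_a\|\Tay_a\varphi\|,\ \
\sup_{a,\ 0\ne y\in p^2\cO_0}|y|^{-h}\,\bigl|\varphi(a\exp y)-\Tay_a\varphi(y)\bigr|_p\Bigr\},
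\]
using the Gauss norm on polynomials. This is a continuous norm on the space of locally analytic functions. For $h=0$ it is the supremum norm.

\begin{defn}
A $\C_p$-valued distribution on $\cG$ is \emph{$h$-admissible} if it is bounded for $\|\cdot\|_h$.
\end{defn}

\begin{prop}\label{prop:extend}
The linear form $\mu$ extends to an $h$-admissible distribution. If $h<1$, the extension is unique.
\end{prop}

\begin{proof}
Let $\mathcal E$ be the span of the functions $y\mapsto\exp\bigl(\sum_{\Sigma^0}r_\sigma(\chi)\sigma(y)\bigr)$, for $\chi\in\fX$. It is finite-dimensional, since $0\le j_\sigma\le k_\sigma$ on $\Sigma^0$. Choose $\chi_1,\dots,\chi_m\in\fX_{n_0}$ giving a basis of $\mathcal E$. Choose also a linear section of the Taylor map from $\mathcal E$ onto its image.

Let $\varphi\in\cA$. Near $y=0$, the function $\varphi(a\exp y)$ agrees with an element of $\mathcal E$. Applying the section to $\Tay_a\varphi$ gives continuous functions $c_i$ on $\cG$, bounded by $C\|\varphi\|_h$, such that
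\[
\Bigl|\varphi(a\exp y)-\sum_ic_i(a)\hat\chi_i(\exp y)\Bigr|_p\le C|y|^h\|\varphi\|_h\qquad(y\in p^{n_0}\cO_0).
\]

For $n\ge n_0$, let $\cG_n$ be the image of $1+p^n\cO_0$ in $\cG$. Choose a continuous section of $\cG\to\cG/\cG_n$, and let $\tilde b$ be the resulting representative of $b\,\cG_n$. Put
\[
\varphi_n(b)=\sum_ic_i(\tilde b)\,\hat\chi_i(\tilde b)^{-1}\,\hat\chi_i(b).
\]
Then $\|\varphi-\varphi_n\|\le Cp^{-nh}\|\varphi\|_h$. The finite order characters of $\cG/\cG_n$ span a dense subspace of its continuous functions, so $\varphi_n$ lies in the uniform closure of $\cA_n$. By Theorem \ref{thm:cong}, $\mu$ extends compatibly to these closures, with norm at most $Cp^{nh}$.

Take $n'\ge n_0$ with $\varphi\in\cA_{n'}$, and write
\[
\varphi=\varphi_{n_0}+\sum_{n_0<n\le n'}(\varphi_n-\varphi_{n-1})+(\varphi-\varphi_{n'}).
\]
Each term contributes at most $C\|\varphi\|_h$ to $\mu(\varphi)$. So $\mu$ is bounded on $\cA$ for $\|\cdot\|_h$. The space of locally analytic functions with this norm has a dense subspace of countable dimension. The Hahn--Banach theorem for spaces of countable type \cite[\S4.2]{PGS} therefore gives the extension.

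Now let $h<1$. A locally analytic function differs from its step approximation of mesh $p^{-n}$ by a function of norm $\|\cdot\|_h=O(p^{-n(1-h)})$. So locally constant functions are dense. Multiplication by $\hat\chi_1^{\pm1}$ is bounded, and $\cA$ contains $\hat\chi_1$ times every locally constant function. Hence $\cA$ is dense, and the extension is unique.

We have used that $\fX$ is non-empty. To see this, note that an infinity type takes units to roots of unity, so it is trivial on the units that are congruent to $1$ modulo a large power of $p$. It therefore belongs to a character of $p$-power conductor.
\end{proof}

\section{Main results}\label{sec:main}

Theorem \ref{thm:cong} and Proposition \ref{prop:extend} together give the following statement, which contains Theorem A and Corollary B.

\begin{thm}\label{main}
Let $F$ be a number field containing a CM field, let $p$ be any prime, and let $\pi$ be a cohomological cuspidal representation of $\GL_2(\A_F)$. Let $\cR$ be a $p$-compatible region. For each $\fp\in B^0$, let $\alpha_\fp$ be a finite slope refinement of $\pi_\fp$, and let $h$ be the sum of the slopes. Then there are a period $\Omega_{\pi,\cR}\in\C^\times$ and an $h$-admissible distribution $\mu_{\pi,\cR}$ on $\mathrm{Cl}_F(p^\infty)$ with the following properties.
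\begin{itemize}
\item[(i)] For every $\chi$ in $\cR$ of conductor dividing $p^\infty$ and of index $\mathbf j$,
\[
\frac{\mu_{\pi,\cR}(\hat\chi)}{\Omega_p^{\mathbf j}}
=E_\infty(\chi)\prod_{\fp\mid p}E_\fp(\chi)\cdot\frac{L(\frac12,\pi\otimes\chi)}{\Omega_{\pi,\cR}\,\Omega_\infty^{\mathbf j}}\ \in\ \Qb .
\]
\item[(ii)] If $h<1$, then $\mu_{\pi,\cR}$ is the only $h$-admissible distribution satisfying (i).
\item[(iii)] If $h=0$, then $\mu_{\pi,\cR}$ is a bounded measure.
\end{itemize}
\end{thm}

The factors $E_v$ and the periods $\Omega_\infty,\Omega_p$ are those of Section \ref{sec:periods}. In the balanced region $\Phi_1=\Phi_2$, so the CM periods may be taken to be $1$, and (i) takes the shape of the interpolation formula of \cite{BW}. Characters with a fixed tame ramification are covered by twisting $\pi$.

\section{Remarks on uniqueness and on the hypotheses}\label{sec:unique}

When $h\ge1$, the last step of the construction uses the Hahn--Banach theorem, and we do not claim that the resulting distribution is canonical. The difficulty is already present in the balanced region, where interpolation need not determine a ray class distribution; see \cite{Loe} and the final section of \cite{BW}. There, overconvergent cohomology singles out one distribution throughout the small slope range. We have not constructed an analogue of this in the mixed regions. The slopes at $B^\pm$ play no part in this question.

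If a region is not $p$-compatible, the expected Hodge--Tate weights exclude Panchishkin's condition, and no bounded measure is predicted. We prove nothing about such regions.

Finally, the period $\Omega_{\pi,\cR}$ is defined automorphically, from the rational structure on cohomology and the value $L(\frac12,\pi\otimes\xi)$. A motive for $\pi$ is not known to exist in this generality, and we do not compare $\Omega_{\pi,\cR}$ with a motivic period.

\end{document}
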